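\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\eval}{Eval}
\DeclareMathOperator{\Odd}{Odd}
\DeclareMathOperator{\Dis}{Dis}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}{Question}

\title{Hilbert's tenth problem for complex meromorphic functions without an evaluation predicate}
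\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Hilbert's Tenth Problem, with coefficients in $\Z[z_1,z_2]$ and no additional predicate, is unsolvable for the holomorphic and for the meromorphic functions on any domain of $\C^m$, $m\ge2$. It is also unsolvable for every field between $\C(z_1,z_2)$ and $\C((z_1,\dots,z_m))$. When the domain is $\C^m$, the integers are positive-existentially definable. In one variable, we show that the problem with coefficients in $\Z[z]$ is unsolvable for the holomorphic and for the meromorphic functions on the unit disc. For meromorphic functions on $\C$, we define vanishing at a point positive-existentially and deduce that the first order theory is undecidable. The existential problem on $\C$ is left open.
\end{abstract}

\tableofcontents

\section{Introduction}

Hilbert's Tenth Problem (H10) is the problem of deciding by an algorithm which polynomial equations have a solution in $\Z$. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat}, it is unsolvable. This paper concerns its analogues for complex analytic functions.

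For a domain $U\subset\C^m$, let $\H(U)$ be the ring of holomorphic functions and $\M(U)$ the field of meromorphic functions on $U$. Let $\D\subset\C$ be the open unit disc. We write $L_r$ for the language of rings, and $L_z$, $L_{z_1,z_2}$ for its expansions by constant symbols for the indicated coordinates.

\begin{theorem}\label{A}\leavevmode
\begin{enumerate}
\item For $m\ge2$ and every domain $U\subset\C^m$, the positive-existential $L_{z_1,z_2}$-theories of $\M(U)$ and $\H(U)$ are undecidable. If $U=\C^m$, then $\Z$ is positive-existentially definable in both structures.
\item The positive-existential $L_z$-theories of $\M(\D)$ and $\H(\D)$ are undecidable.
\item The first order $L_r$-theory of $\M(\C)$ is undecidable.
\end{enumerate}
\end{theorem}

Item 2, for example, says that no algorithm can tell whether a system of polynomial equations over $\Z[z]$ has a solution in functions meromorphic on $\D$. No initial conditions are attached to the system.

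Theorem \ref{A} follows from Theorems \ref{several}, \ref{disc} and \ref{plane} below. We first recall what was known. Denef \cite{Denef} proved that H10 is unsolvable for $\C[z]$ and for $\R(z)$, and Kim and Roush \cite{KR} proved it for $\C(z_1,z_2)$; see also \cite{Eis} and the survey \cite{PZ}. For non-Archimedean entire and meromorphic functions, see \cite{LP,Vid,Pas17}. For rings of transcendental complex functions, the results closest to ours are the following.

\begin{enumerate}
\item Pheidas and Vidaux \cite{PV} treat the rings $R\supset\C[z_1,z_2]$ of functions that are meromorphic near a connected set $B\subset\C^m$, where $m\ge2$ and $B$ contains a whole line parallel to the $z_1$-axis inside $\{z_2=0\}$. They define $\Z$ positive-existentially in $R$. Their language contains, besides $z_1$ and $z_2$, a predicate $\ne$ for the non-zero functions, a predicate $C$ for the constants (not needed if $B=\C^m$), and a predicate $\eval$ for the functions that vanish when evaluated first at $z_1=0$ and then at $z_2=0$.
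\item In one variable, H10 over $L_z$ is unsolvable for certain proper subrings of $\H(\C)$: exponential polynomials \cite{CGPPV}, lacunary functions of finite order \cite{GP}, and functions of order at most a given bound \cite{Pas24}.
\end{enumerate}
As for first order theories, R.~Robinson \cite{Rob} proved that $\H(\C)$ is undecidable, and Pasten \cite{Pas17} proved this for meromorphic functions in odd characteristic. To our knowledge the case of $\M(\C)$ was open.

We now state the main results. Write $\C((z_1,\dots,z_m))$ for the field of fractions of $\C[[z_1,\dots,z_m]]$. Taylor expansion at a point with $z_1=z_2=0$ embeds each of the rings of \cite{PV} in such a field.

\begin{theorem}\label{several}
Let $m\ge2$, and let $R$ be a ring with $\C[z_1,z_2]\subset R\subset\C((z_1,\dots,z_m))$.
\begin{enumerate}
\item The positive-existential theory of $R$ over $L_{z_1,z_2}\cup\{\ne\}$ is undecidable.
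\item If $R$ is a field, or if $R\subset\H(U)$ for a domain $U$ containing the origin, then the positive-existential $L_{z_1,z_2}$-theory of $R$ is undecidable.
\item If $R\subset\H(\C^m)$ or $R=\M(\C^m)$, then $\Z$ is positive-existentially definable in $R$ over $L_{z_1,z_2}$.
\end{enumerate}
\end{theorem}

Thus the undecidability theorem of \cite{PV} holds without $\eval$, without $C$, and without the line in $B$. Neither $\ne$ nor the hypothesis $m\ge2$ can be dropped from item 1. Indeed, the positive-existential $L_{z_1,z_2}$-theory of $\C[[z_1,z_2]]$ is decidable by effective Artin approximation \cite{BDLD}, and germs in one variable have a decidable theory \cite{Koc}.

\begin{theorem}\label{disc}
In each of $\M(\D)$ and $\H(\D)$, the set of functions $f$ that are holomorphic at $0$ and satisfy $f(0)\in\Z$ is positive-existentially definable over $L_z$. Hence H10 over $L_z$ is unsolvable for both.
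\end{theorem}

\begin{theorem}\label{plane}
In $\M(\C)$, the relation ``$a\in\C$ and $f(a)=0$'' is positive-existentially definable over $L_z$, and $\Z$ is first order definable over $L_r$.
\end{theorem}

Several ideas in the proofs come from earlier work. The twisted elliptic curve of Section \ref{secloc} is Denef's \cite{Denef}. The use of a conic to compare multiples of two independent points is due to Kim and Roush \cite{KR}; we add that their test survives passage to power series after one blow-up. Predicates on the parity of orders go back to Pheidas \cite{Phe}, and over global fields they have recently been obtained from Hasse principles for curves of genus one (see \cite{Fehm} and its references). Lemma \ref{hasse} is an analytic counterpart. We also borrow the use of traces of quaternions of norm one from Poonen \cite{Poo}, the definition of non-zero elements from Moret-Bailly \cite{MB}, and the definition of integers by induction on zeros from \cite{Rob}. We have not seen the other main ingredient elsewhere: the equality case of the Schwarz lemma makes a uniformising function diophantine on the disc.

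That ingredient has no analogue on the plane, and we do not settle the best known problem in the area.

\begin{question}
Is H10 over $L_z$ unsolvable for $\H(\C)$, or for $\M(\C)$?
\end{question}

By Theorem \ref{plane}, adding a predicate for vanishing at $0$ does not change this question for $\M(\C)$. Our results also leave the following.

\begin{question}
Is $\Z$ itself positive-existentially definable in $\M(\D)$ over $L_z$?
\end{question}

\section{Sketch of proof and Notation}

We call a relation \emph{diophantine} if it is positive-existentially definable in the language under discussion. In a field, inequations and quotients may be used freely in such definitions. For a non-zero meromorphic function $a$ of one variable, $\Odd(a)$ denotes the set of points at which $a$ has odd order.

In Section \ref{secodd} we show that the condition $\Odd(a)\cap\Odd(b)=\emptyset$ is diophantine in $\M(\C)$ and in $\M(\D)$. It is equivalent to the existence of a point on a certain curve of genus one. Vanishing at a point can be expressed in terms of it.

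In Section \ref{secloc} we work with power series in $z_1,z_2$. We twist an elliptic curve once in the variable $z_2/z_1$ and once in the variable $z_1$. Both twists may have uncountably many points, and we attach to each point its linear term at the origin of the blow-up. For the first twist this term is an integer, because the point restricts to an algebraic map on the exceptional line. A conic detects proportionality of linear terms, and this gives multiplication.

In Section \ref{secdisc} we use the function $W$ on $\D$ that uniformises the curve $y^2=1+w^6$. The Schwarz lemma lets us single out $\pm W$, and then $W\circ B$ for Blaschke products $B$ of degree two with zeros $0$ and $a$. With these we can express that $a$ is a zero or a pole of $W$. Such points form an orbit of an arithmetic Fuchsian group, from which we recover $\Z$.

The theorems are deduced in Section \ref{seclog}.

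\section{Points of odd order}\label{secodd}

In this section $U$ is $\C$ or $\D$. We use the Weierstrass theorem: every divisor on a non-compact connected Riemann surface is the divisor of a meromorphic function \cite[\S26]{For}. Since $U$ is simply connected, a non-zero $a\in\M(U)$ is a square if and only if $\Odd(a)=\emptyset$.

\subsection{A local-global principle}

\begin{notation}
We write $\Dis(a,b)$ for the formula
$$
\exists y,p,q\quad y^2-1=ap^2\ \wedge\ y^2+1=bq^2 .
$$
\end{notation}

\begin{lemma}\label{local}
Let $v$ be a discrete valuation of a field, with $v(2)=0$. If $a,b\ne0$ and $\Dis(a,b)$ holds, then $v(a)$ and $v(b)$ are not both odd.
\end{lemma}
\begin{proof}
If both are odd, then each of $y^2\pm1$ is zero or has odd valuation. But if $v(y)<0$, both have valuation $2v(y)$. If $v(y)\ge0$, one of them has valuation $0$, because their difference is $2$.
\end{proof}

\begin{lemma}\label{hasse}
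For non-zero $a,b\in\M(U)$, the formula $\Dis(a,b)$ holds in $\M(U)$ if and only if $\Odd(a)\cap\Odd(b)=\emptyset$.
\end{lemma}
\begin{proof}
One direction is Lemma \ref{local}. Suppose that $A=\Odd(a)$ and $B=\Odd(b)$ are disjoint. If $A$ is empty, then $a$ is a square and we take $y=i$. If $B$ is empty we take $y=1$. So assume that neither is empty.

Let $S$ be the Riemann surface of $\sqrt{ab}$. It is a connected double cover of $U$, branched exactly over $A\cup B$. Let $\iota$ be its involution. Choose a holomorphic function $g$ on $S$ with a simple zero at each point over $B$ and no other zero, and put
$$
f=\frac{g}{g\circ\iota}.
$$
Then $f$ maps $S$ holomorphically to $\C^*$, and $f\circ\iota=1/f$. Over $A$ we have $f=1$. Over $B$ we have $f=-1$, since $\iota$ changes the sign of a suitable local coordinate there.

Let $\mathcal C$ be the smooth projective model of $\eta^2=1-y^4$, seen as an elliptic curve with origin $(y,\eta)=(1,0)$. Negation on $\mathcal C$ is $\eta\mapsto-\eta$, so $(i,0)$ has order $2$. Write $\mathcal C=\C/\Omega$ and choose $\lambda\in\Omega$ such that $\lambda/2$ represents $(i,0)$. The rule $e^{2\pi is}\mapsto s\lambda$ defines a holomorphic homomorphism $\C^*\to\mathcal C$ that sends $-1$ to $(i,0)$. Composing it with $f$, we get a non-constant map $(y,\eta)\colon S\to\mathcal C$ with $y\circ\iota=y$ and $\eta\circ\iota=-\eta$. Hence $y$ and $\eta/\sqrt{ab}$ belong to $\M(U)$, and
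$$
\Odd(1-y^4)=\Odd(ab)=A\cup B,\qquad y=1\text{ on }A,\qquad y=i\text{ on }B.
$$
The functions $y^2-1$ and $y^2+1$ have poles of even order and no common zero. It follows that $\Odd(y^2-1)=A$ and $\Odd(y^2+1)=B$. Therefore $(y^2-1)/a$ and $(y^2+1)/b$ are squares.
\end{proof}

\subsection{Vanishing and common zeros}

We write $\Van(d,g)$ for $d\ne0\wedge\Dis(d,1+g^2/d)$.

\begin{corollary}\label{van}\leavevmode
\begin{enumerate}
\item Let $d\in\H(U)$ have at least one zero, and only simple zeros. For $g\in\M(U)$, the formula $\Van(d,g)$ holds if and only if $g$ vanishes at every zero of $d$.
\item The relation $\Odd(a)\cap\Odd(b)\subset\Odd(c)$, on non-zero $a,b,c\in\M(U)$, is diophantine.
\end{enumerate}
\end{corollary}
\begin{proof}
At a zero of $d$, the order of $1+g^2/d$ is $0$ if $g$ vanishes there, and is negative and odd otherwise. This gives item 1.

For item 2 we use the formula
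$$
\exists e\ne0\quad \Dis(ae,b)\wedge\Dis(e,ce).
$$
The first conjunct implies $\Odd(a)\cap\Odd(b)\subset\Odd(e)$, and the second says that $\Odd(e)\subset\Odd(c)$. Conversely, if the relation holds, any $e$ with $\Odd(e)=\Odd(a)\cap\Odd(b)$ is a witness.
\end{proof}

\section{Integrality on the exceptional line}\label{secloc}

In this section $k$ is an algebraically closed field containing $\C$, and $F$ is any field with
$$
\C(z_1,z_2)\subset F\subset\Frac k[[z_1,z_2]].
$$
Let $E$ be the elliptic curve $Y^2=X^3+X+1$, with neutral element $O$. Its $j$-invariant $6912/31$ is not an integer, so its endomorphism ring over $k$ is $\Z$.

\subsection{Points over a power series ring}

The next lemma is a special case of a well-known extension property of maps to abelian varieties. We include an elementary proof.

\begin{lemma}\label{extend}
If $\A$ is a ring of formal power series in two variables over $k$, then $E(\Frac\A)=E(\A)$.
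\end{lemma}
\begin{proof}
The ring $\A$ is factorial and its units are squares. Let $\m$ be its maximal ideal. We claim that if $p,q\in\m$ are coprime, then their $k$-span does not contain four pairwise non-proportional squares.

Take a counterexample for which the smaller of the $\m$-adic orders of $p$ and $q$ is minimal. This number depends only on the span. After scaling, the four squares are
$$
p_1^2,\quad q_1^2,\quad p_1^2-\alpha^2q_1^2,\quad p_1^2-\beta^2q_1^2,
$$
with $p_1,q_1\in\m$ coprime, $\alpha,\beta\in k^*$ and $\alpha^2\ne\beta^2$. The elements $p_1\pm\alpha q_1$ are coprime and their product is a square, so both are squares. The same holds for $p_1\pm\beta q_1$. Thus $(p_1,q_1)$ is a counterexample of half the order, which proves the claim.

Now let $(X,Y)\in E(\Frac\A)$, and write $X=p/q$ with $p,q$ coprime. If $q$ is a unit, then $X,Y\in\A$. Suppose that $q\in\m$. If $e_1,e_2,e_3$ are the roots of $X^3+X+1$, then
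$$
(q^2Y)^2=q(p-e_1q)(p-e_2q)(p-e_3q).
$$
The four factors are pairwise coprime, so each is a square, and $p$ is a unit by the claim. Hence $q=c^2$ and $Y=b/c^3$ with $b$ a unit. The point is $[pc:b:c^3]\in E(\A)$.
\end{proof}

Let $E_0(\A)$ be the group of points of $E(\A)$ that reduce to $O$ modulo $\m$. Put $t=X/Y$, with $t(O)=0$. By the formal group law \cite[Ch.~IV]{Sil}, the function $t$ maps $E_0(\A)$ to $\m$, and
\begin{equation}\label{formal}
t(P+Q)\equiv t(P)+t(Q)\pmod{\m^2}.
\end{equation}

\subsection{Linear terms}

Put $u=z_2/z_1$ and $v=z_1$, so that $k[[z_1,z_2]]\subset k[u][[v]]\subset k[[u,v]]$.

\begin{notation}\leavevmode
\begin{itemize}
\item $\sigma=\sqrt{u+u^3+u^4}$ and $\tau=\sqrt{v+v^3+v^4}$.
\item $\A=k[[\sigma,\tau]]$, with maximal ideal $\m$. We have $k[[u,v]]=k[[\sigma^2,\tau^2]]$.
\item $K=F(\sigma,\tau)\subset\Frac\A$. It has the basis $1,\sigma,\tau,\sigma\tau$ over $F$.
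\item $P_1=(1/u,\sigma/u^2)$ and $P_2=(1/v,\tau/v^2)$, both in $E(K)$.
\item $G_1=\{O\}\cup\{(x,\sigma y)\in E(K)\colon x,y\in F\}$, and $G_2$ is defined in the same way with $\tau$ in place of $\sigma$.
\item $H_j=2G_j\cup(2G_j+P_j)$ for $j=1,2$.
\end{itemize}
\end{notation}

The set $G_1$ is the group of points of $E(F(\sigma))$ that are sent to their negatives by $\sigma\mapsto-\sigma$, and similarly for $G_2$. So $H_j$ is a group containing $P_j$.

\begin{lemma}\label{linear}
The groups $H_1$ and $H_2$ lie in $E_0(\A)$. There are homomorphisms $\nu_1\colon H_1\to\Z$ and $\nu_2\colon H_2\to k$, with $\nu_j(P_j)=1$, such that for $A\in H_1$ and $Q\in H_2$,
$$
t(A)\equiv\nu_1(A)\,\sigma\quad\text{and}\quad t(Q)\equiv\nu_2(Q)\,\tau\pmod{\m^2}.
$$
Moreover, $t(Q)/\tau$ lies in $F\cap k[[z_1,z_2]]$ and has constant term $\nu_2(Q)$.
\end{lemma}
\begin{proof}
A point $P\in G_1$ lies in $E(\A)$ by Lemma \ref{extend}. The automorphism $\sigma\mapsto-\sigma$ of $\A$ sends $P$ to $-P$ and is trivial modulo $\m$. Hence $2P\in E_0(\A)$. Also $P_1\in E_0(\A)$ and $t(P_1)=u/\sigma\equiv\sigma\pmod{\m^2}$. So $H_1\subset E_0(\A)$. For $A\in H_1$, the series $t(A)$ is odd in $\sigma$, so its linear term is a multiple of $\sigma$. By \eqref{formal}, the coefficient is a homomorphism $\nu_1\colon H_1\to k$. The same argument gives $\nu_2$.

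To see that $\nu_1$ takes integral values, reduce $P\in G_1$ modulo $\tau$. Because $F\subset\Frac(k[u][[v]])$, an element of $F$ with non-negative $\tau$-adic order has its residue in $k(u)$. The reduction $\bar P$ therefore lies in $E(k(u,\sigma))$. Now $k(u,\sigma)$ is the function field of $E$ over $k$, and $P_1$ corresponds to the identity map of $E$. Hence $\bar P=nP_1+P_0$, with $n\in\Z$ and $P_0\in E(k)$. Applying $\sigma\mapsto-\sigma$ gives $2P_0=O$. So $t(2P)\equiv t(2nP_1)\pmod\tau$, and $\nu_1(2P)=2n$.

For the last assertion, apply the first paragraph to $H_2$ and the ring $k[[\tau,z_2]]$, which contains $k[[z_1,z_2]]=k[[\tau^2,z_2]]$. It shows that $t(Q)$ lies in this ring and is odd in $\tau$. Hence $t(Q)/\tau\in k[[z_1,z_2]]$. This element lies in $F$ by the definition of $G_2$, and the substitution $z_2=uv$ does not change its constant term.
\end{proof}

\subsection{Multiplication}

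For $P,Q\in E(K)\cap E_0(\A)$, write $P\sim Q$ if the equation
$$
t(P)X^2+t(Q)Y^2=Z^2
$$
has a non-trivial solution in $K$.

\begin{lemma}\label{conic}\leavevmode
\begin{enumerate}
\item If $P\sim Q$, then the linear terms of $t(P)$ and $t(Q)$ are linearly dependent over $k$.
\item For every $n\in\Z$ we have $nP\sim P$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the linear terms are independent, then $\A=k[[t_1,t_2]]$ with $t_1=t(P)$ and $t_2=t(Q)$. Take $X,Y,Z\in\A$. When they are non-zero, the series $t_1X^2$, $t_2Y^2$ and $Z^2$ have lexicographically least exponents congruent modulo $2$ to $(1,0)$, $(0,1)$ and $(0,0)$ respectively. These exponents are distinct, so the equation forces $X=Y=Z=0$.

For item 2, both $t(nP)$ and $t(P)$ lie in the field generated over $\C$ by the coordinates of $P$, which has transcendence degree at most $1$. By Tsen's theorem, every ternary quadratic form over such a field has a non-trivial zero.
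\end{proof}

For $A_1,A_2,A_3\in H_1$, let $\Mult(A_1,A_2,A_3)$ be the condition
$$
\exists Q\in H_2\quad A_1+Q\sim P_1+P_2\ \wedge\ A_3+Q\sim A_2+P_2 .
$$
Let $\Theta\subset F$ be the set of the elements $t(Q)/\tau$, where $Q\in H_2$ satisfies $A+Q\sim P_1+P_2$ for some $A\in H_1$.

\begin{lemma}\label{mult}\leavevmode
\begin{enumerate}
\item If $\Mult(A_1,A_2,A_3)$ holds, then $\nu_1(A_3)=\nu_1(A_1)\nu_1(A_2)$.
\item For all $a,b\in\Z$, $\Mult(aP_1,bP_1,abP_1)$ holds.
\item Every element of $\Theta$ lies in $k[[z_1,z_2]]$ and has its constant term in $\Z$. For each $n\in\Z$, the set $\Theta$ contains a function $s_n\in\Q(z_1)$ with $s_n(0)=n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a_j=\nu_1(A_j)$ and $c=\nu_2(Q)$. By \eqref{formal} and Lemma \ref{conic}, the first conjunct of $\Mult$ makes $a_1\sigma+c\tau$ proportional to $\sigma+\tau$, so $c=a_1$. The second makes $a_3\sigma+c\tau$ proportional to $a_2\sigma+\tau$, so $a_3=ca_2$. This proves item 1 and, with Lemma \ref{linear}, the first half of item 3.

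For item 2 take $Q=aP_2$. The two conjuncts become $a(P_1+P_2)\sim P_1+P_2$ and $a(bP_1+P_2)\sim bP_1+P_2$, and they hold by Lemma \ref{conic}. In the same way, $s_n=t(nP_2)/\tau$ belongs to $\Theta$.
\end{proof}

Represent elements of $K$ by their four coordinates over $F$, and treat $O$ as a separate case. Then the group law, the groups $H_j$, the relations $\sim$ and $\Mult$, and the set $\Theta$ are given by positive-existential $L_{z_1,z_2}$-formulas \emph{that do not depend on $F$}. In particular, taking $F=\C(z_1,z_2)$, we see that the witnesses for item 2 and for $s_n\in\Theta$ can be chosen to be rational functions.

\section{Integrality at the centre of the disc}\label{secdisc}

In this section we work in $\M(\D)$ over $L_z$. We write $f\equiv g\pmod{z^n}$ for $\ord_0(f-g)\ge n$. For each fixed $n\ge0$ this relation is diophantine, as it is expressed by $\Van(z,z^{1-n}(f-g))$. In particular, so is holomorphy at $0$.

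\subsection{Uniformisation}

Let $\omega=e^{i\pi/3}$. On $V=\R\times\C$ consider the Lorentzian form
$$
\langle(t,\xi),(t',\xi')\rangle=tt'-2\operatorname{Re}(\xi\bar\xi'),
$$
which takes integral values on the lattice $\Lambda=\Z\times\Z[\omega]$. We identify the hyperbolic plane $\{x=(t,\xi)\colon\langle x,x\rangle=1,\ t>0\}$ with $\D$ by $(t,\xi)\mapsto a=\sqrt2\,\xi/(1+t)$. Then
\begin{equation}\label{tofa}
t=\frac{1+|a|^2}{1-|a|^2}.
\end{equation}

The vectors $n_j=(1,\omega^j)$ satisfy $\langle n_j,n_j\rangle=-1$ and $\langle n_j,n_{j+1}\rangle=0$. The six inequalities $\langle x,n_j\rangle\ge0$ define a regular right-angled hexagon $\Pi$ with centre $0$. Its vertices are the points $(\sqrt3,e^{i\pi/6}\omega^j)$. In $\D$, these are the points
$$
re^{i\pi/6}\omega^j,\qquad\text{where } r^2=2-\sqrt3,\ r>0 .
$$
Let $\Gamma$ be the group generated by the reflections $x\mapsto x+2\langle x,n_j\rangle n_j$ in the sides of $\Pi$. It preserves $\Lambda$. By Poincar\'e's polygon theorem, $\Pi$ is a fundamental domain for $\Gamma$, so its images tile $\D$. Let $\Sigma=\Gamma\cdot0$ be the set of centres of the tiles.

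\begin{lemma}\label{tiling}
We have $\Sigma=\{(t,\xi)\in\Lambda\colon t^2-2|\xi|^2=1,\ t>0\}$. The only vertices of the tiling of modulus at most $r$ are the six vertices of $\Pi$.
\end{lemma}
\begin{proof}
The right-hand side is $\Gamma$-invariant. It meets $\Pi$ only in $(1,0)$, because $1\le t\le\sqrt3$ on $\Pi$. This proves the equality.

The vertices of $\Pi$ are the points $(3,(1+\omega)\omega^j)/\sqrt3$. So every vertex of the tiling is $(t,\xi)/\sqrt3$, with $(t,\xi)\in\Lambda$, $t>0$ and $t^2-2|\xi|^2=3$. Modulus at most $r$ means $t\le3$. This forces $t=3$ and $|\xi|^2=3$, which has six solutions.
\end{proof}

Let $W$ be the conformal map from the interior of $\Pi$ onto the unit disc with $W(0)=0$ and $W'(0)>0$. By uniqueness it commutes with the symmetries of $\Pi$. Hence it sends the vertex $re^{i\pi/6}\omega^j$ to $e^{i\pi/6}\omega^j$, and
\begin{equation}\label{Wexp}
W(\omega z)=\omega W(z),\qquad W(z)=W'(0)z+O(z^7).
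\end{equation}
By Schwarz reflection, $W$ extends to a meromorphic function on $\D$. The extension is the quotient map by the orientation-preserving subgroup of $\Gamma$. It has local degree $2$ at the vertices of the tiling, which are exactly the points where $W^6=-1$, and local degree $1$ elsewhere. Its zeros and poles are simple, and
$$
\Odd(W)=\Sigma .
$$
It follows that $1+W^6=Y^2$ for some $Y\in\M(\D)$ with $Y(0)=1$. Let $\mathcal X$ be the smooth projective model of $y^2=1+w^6$. The map $w\colon\mathcal X\to\mathbb P^1$ is branched over the same six points as $W$, with the same local degrees. Therefore $(W,Y)\colon\D\to\mathcal X$ is an unramified covering.

\subsection{Rigidity}

\begin{notation}
Let $\mathcal B$ be the set of holomorphic functions $\psi$ on $\D$ with $|\psi|\le1$. For $\psi\in\mathcal B$, put
$$
h_\psi(z)=\frac{W(z\psi(z))}{W(z)},
$$
and let $\mathcal S=\{h_\psi\colon\psi\in\mathcal B\}$.
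\end{notation}

By \eqref{Wexp} we have
\begin{equation}\label{jet}
h_\psi\equiv\psi\pmod{z^2}.
\end{equation}

\begin{lemma}[Rigidity Lemma]\label{rigid}
The sets $\{W,-W\}$ and $\mathcal S$ are diophantine.
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the diophantine set of the functions $g$ such that $g(0)=0$ and $1+g^6$ is a square. For such a $g$, choose the square root $y$ with $y(0)=1$. The map $(g,y)\colon\D\to\mathcal X$ lifts through the covering $(W,Y)$ to a holomorphic map $\D\to\D$ that fixes $0$. By the Schwarz lemma, the lift is $z\psi(z)$ with $\psi\in\mathcal B$. Conversely, each $W(z\psi(z))$ lies in $\mathcal W$. Thus
$$
\mathcal W=\{W(z\psi(z))\colon\psi\in\mathcal B\}.
$$

The polynomial $d=z^4+4z^2+1$ has exactly two zeros in $\D$, namely the vertices $\pm ir$ of $\Pi$, and they are simple. We claim that $g\in\mathcal W$ satisfies $\Van(d,g^2+1)$ if and only if $g=\pm W$. Since $W(\pm ir)=\pm i$, both $W$ and $-W$ qualify.

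Conversely, let $g=W(z\psi(z))$ satisfy $g(ir)^2=-1$. Then $ir\,\psi(ir)$ is a vertex of the tiling of modulus at most $r$. By Lemma \ref{tiling}, $\psi(ir)=\omega^j$ for some $j$. By the maximum principle $\psi$ is constant, so $g=\omega^jW$. Now $g(ir)^2=-1$ gives $\omega^j=\pm1$, as claimed.

Finally, $\mathcal W=-\mathcal W$, so $\mathcal S=\{g/w\colon g\in\mathcal W,\ w=\pm W\}$.
\end{proof}

\subsection{Testing a variable point}

Let $T\subset\Z$ be the set of first coordinates $t$ of the points $(t,\xi)\in\Sigma$.

\begin{lemma}\label{orbit}
The set of the functions $f$ that are holomorphic at $0$ and satisfy $f(0)\in T$ is diophantine.
\end{lemma}
\begin{proof}
Let $\mathcal U=\{(e,e^*)\in\mathcal S^2\colon ee^*\equiv1\pmod z\}$. By \eqref{jet} and the maximum principle, $\mathcal U$ consists of the pairs $(h_\zeta,h_{\bar\zeta})$ with $\zeta$ a constant of modulus $1$.

Consider the following diophantine condition on a function $f$ holomorphic at $0$. There exist $w=\pm W$, three pairs $(e_j,e_j^*)\in\mathcal U$ for $j=0,1,2$, and non-zero $g_1,g_2\in\mathcal S$ such that, with $c=e_1+e_2$ and $c^*=e_1^*+e_2^*$:
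\begin{itemize}
\item[(a)] $f\cdot(1-cc^*)\equiv1+cc^*\pmod z$;
\item[(b)] $g_1\equiv c-(1-cc^*)z$ and $g_2\equiv e_0g_1\pmod{z^2}$;
\item[(c)] $\Odd(wg_1)\cap\Odd(wg_2)\subset\Odd(w)$.
\end{itemize}
By \eqref{jet}, there are constants $a$ and $\zeta$ such that $c\equiv a$, $c^*\equiv\bar a$ and $e_0\equiv\zeta$ modulo $z^2$. Every pair with $|a|\le2$ and $|\zeta|=1$ occurs.

Suppose that the condition holds. By (a), $|a|\ne1$ and $f(0)=(1+|a|^2)/(1-|a|^2)$. Write $g_1=h_\psi$. By (b), $\psi(0)=a$, so $|a|<1$, and $\psi'(0)=-(1-|a|^2)$. This is the case of equality in the Schwarz--Pick lemma. Hence $\psi$ is the automorphism
$$
\psi_a(z)=\frac{a-z}{1-\bar az}=a-(1-|a|^2)z+O(z^2).
$$
In the same way $g_2=h_{\zeta\psi_a}$. Put $B(z)=z\psi_a(z)$. Then $wg_1=\pm W(B)$ and $wg_2=\pm W(\zeta B)$. If $a\ne0$, both functions have a simple zero at $a$, so (c) gives $a\in\Sigma$. If $a=0$, then $a\in\Sigma$ as well. By \eqref{tofa}, $f(0)\in T$.

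Conversely, let $f(0)=(1+|a|^2)/(1-|a|^2)$ with $a\in\Sigma$. As $\Sigma$ is countable, there is a $\zeta$ of modulus $1$ that is not a quotient of two non-zero points of $\Sigma\subset\D$. Choose pairs in $\mathcal U$ that give these $a$ and $\zeta$, and take $w=W$, $g_1=h_{\psi_a}$ and $g_2=h_{\zeta\psi_a}$. Then (a) and (b) hold. If $p$ belongs to the left-hand side of (c), then both $B(p)$ and $\zeta B(p)$ lie in $\Sigma$. So $B(p)=0$, and $p\in\{0,a\}\subset\Sigma$. Thus (c) holds.
\end{proof}

\subsection{Integral values}

We use the following standard facts about a quaternion algebra $D$ over $\Q$ that is split at infinity \cite[Ch.~I and III]{Vig}.
\begin{itemize}
\item An order is maximal if its reduced discriminant is the product of the primes ramified in $D$.
\item A quadratic field embeds in $D$ if none of these primes splits in it.
\item Every element integral over $\Z$ lies in a maximal order, and all maximal orders are conjugate.
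\end{itemize}

\begin{lemma}\label{traces}
For every integer $n\equiv3\pmod6$, there is a linear map $g\colon V\to V$ with $g(\Sigma)\subset\Sigma$ and $\tr g=n^2-1$.
\end{lemma}
\begin{proof}
The ring
$$
\mathcal O=\left\{\begin{pmatrix}\alpha&\sqrt2\,\beta\\ \sqrt2\,\bar\beta&\bar\alpha\end{pmatrix}\colon\alpha,\beta\in\Z[\omega]\right\}
$$
is an order in the quaternion algebra $D=(-3,2)_\Q$, which is ramified exactly at $2$ and $3$. The norm form of $\mathcal O$ is $|\alpha|^2-2|\beta|^2$, and the associated trace form has determinant $3\cdot12=36$. So $\mathcal O$ has reduced discriminant $6$ and is maximal.

The polynomial $X^2-nX+1$ is irreducible modulo $2$ and modulo $3$. By the facts above it has a root in $D$, and after conjugation a root $\gamma\in\mathcal O$. This matrix has trace $n$ and determinant $1$.

Identify $(t,\xi)\in V$ with the Hermitian matrix
$$
H=\begin{pmatrix}t&\sqrt2\,\xi\\ \sqrt2\,\bar\xi&t\end{pmatrix},
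$$
and put $g(H)=\gamma H\gamma^*$, where $\gamma^*\in\mathcal O$ is the conjugate transpose. By Lemma \ref{tiling}, $\Sigma$ is the set of positive definite Hermitian elements of $\mathcal O$ of determinant $1$. Hence $g(\Sigma)\subset\Sigma$.

With $J=\operatorname{diag}(1,-1)$ we have $J\gamma^*J=\gamma^{-1}$, so $g(H)J=\gamma(HJ)\gamma^{-1}$. The matrices $HJ$ form a real form of $\mathfrak{sl}_2(\C)$. So $\tr g$ is the trace of $\gamma$ in the adjoint representation, which is $n^2-1$.
\end{proof}

\begin{corollary}\label{allZ}
There are a linear form $\ell$ in nine variables, with integer coefficients, and an integer $N\ge1$ such that
$$
\Z=\ell(T^9)-\ell(T^9)+\{0,1,\dots,N-1\}.
$$
\end{corollary}
\begin{proof}
For $x,y\in\Sigma$ we have $\langle x,y\rangle\in T$, as one sees by moving $y$ to $(1,0)$ with an element of $\Gamma$. The points $x_1=(1,0)$, $x_2=(3,2)$ and $x_3=(3,2\omega)$ lie in $\Sigma$. Their Gram matrix $M$ is integral and has determinant $48$, so they form a basis of $V$. For every linear map $g$,
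$$
48\tr g=\sum_{i,j}48(M^{-1})_{ij}\,\langle gx_i,x_j\rangle .
$$
Let $\ell$ be the form with coefficients $48(M^{-1})_{ij}$. By Lemma \ref{traces}, $\ell(T^9)$ contains $48(n^2-1)$ for all $n\equiv3\pmod6$. Since $(6j+3)^2-(6j-3)^2=72j$, we may take $N=48\cdot72$.
\end{proof}

\section{Logical consequences}\label{seclog}

By Picard's theorem, a holomorphic map from $\C$ to a curve of genus $2$ is constant. Restricting to lines, we see that the formula $\exists y\ y^2=1+c^6$ defines $\C$ in every ring between $\C$ and $\M(\C^m)$.

\begin{proof}[Proof of Theorem \ref{several}]
Let $k$ be an algebraic closure of $\C((z_3,\dots,z_m))$, with $k=\C$ if $m=2$. Then Section \ref{secloc} applies to $F=\Frac R$.

\emph{Item 1.} H10 over $\Z$ reduces to finite systems of equations of the forms $x_i=1$, $x_i+x_j=x_l$ and $x_ix_j=x_l$. To such a system, attach the sentence $\varphi$ which says that there exist points $A_i\in H_1$ satisfying, respectively,
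$$
A_i=P_1,\qquad A_i+A_j=A_l,\qquad \Mult(A_i,A_j,A_l).
$$
If $\varphi$ holds in $F$, then the integers $\nu_1(A_i)$ solve the system, by Lemmas \ref{linear} and \ref{mult}. If integers $a_i$ solve the system, then the points $A_i=a_iP_1$ show that $\varphi$ holds, with witnesses in $\C(z_1,z_2)$. To pass from $F$ to $R$, write each variable as a fraction with non-zero denominator and clear denominators.

\emph{Item 2.} There is nothing more to prove for a field. Let $R\subset\H(U)$. Since the witnesses above are rational, it is enough to require the denominators to lie in a diophantine set $\mathcal N$ with
$$
\C[z_1,z_2]\setminus\{0\}\subset\mathcal N\subset R\setminus\{0\}.
$$
Fix an integer $n\ge1$ such that $U$ contains the polydisc of radius $2/n$ about the origin. Let $\mathcal N$ be the set of the elements $g_1(g_2g_3+z_1h)$, with $g_1,g_2,g_3,h\in R$, such that each of
$$
(g_1,\ nz_1-1,\ z_2),\qquad(g_2,\ z_1,\ nz_2-1),\qquad(g_3,\ z_1,\ z_2)
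$$
is the unit ideal of $R$. For such an element $g_1\ne0$, and neither $g_2$ nor $g_3$ vanishes identically on the slice $z_1=0$ of the polydisc. So $0\notin\mathcal N$. On the other hand, every non-zero polynomial can be written as $z_1^a(z_2^bg_3(z_2)+z_1h)$ with $g_3(0)\ne0$, and hence lies in $\mathcal N$.

\emph{Item 3.} Let $R\subset\H(\C^m)$. We claim that $c\in\Z$ if and only if $c\in\C$ and there are $a,b\in R$ with
$$
a/b\in\Theta,\qquad z_1\mid b-1,\qquad z_1\mid a-cb .
$$
Here the formula for $\Theta$ is translated with denominators in $\mathcal N$. If these conditions hold, then $c$ is the constant term of $a/b\in k[[z_1,z_2]]$, which is an integer by Lemma \ref{mult}. If $c\in\Z$, write $s_c=a/b$ with $a,b\in\C[z_1]$ and $b(0)=1$.

For $R=\M(\C^m)$ we use the formula
$$
c\in\C\ \wedge\ \exists s\in\Theta\ \ \Van(z_1,s-c).
$$
If it holds, Lemma \ref{local} for the $z_1$-adic valuation shows that $z_1$ divides $s-c$ in $k[[z_1,z_2]]$. So $c$ is the constant term of $s$, and $c\in\Z$. If $c\in\Z$, take $s=s_c$. Corollary \ref{van} then provides witnesses that are meromorphic functions of $z_1$ alone.
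\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
For $\M(\D)$, the definability follows from Lemma \ref{orbit} and Corollary \ref{allZ}. It passes to $\H(\D)$ by taking fractions, provided that $f\ne0$ is diophantine in $\H(\D)$. Now $f\ne0$ holds if and only if $f=g_1g_2$, where $(g_1,z)$ and $(g_2,2z-1)$ are both the unit ideal: take for $g_2$ a suitable power of $z$.

Finally, a polynomial over $\Z$ has an integral zero if and only if it has a zero whose coordinates lie in the set just defined, as one sees by evaluating at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
For $a\in\C$, Corollary \ref{van} shows that $f(a)=0$ is expressed by $\Van(z-a,f)$. This is the first assertion.

For $w,f\in\M(\C)$, put $Z_{w,f}=\{a\in\C\colon\Van(w-a,f)\}$. These sets are uniformly definable over $L_r$ from the parameters $w$ and $f$. Let $I$ be the intersection of all the sets $Z_{w,f}$ that contain $0$ and are stable under $a\mapsto a\pm1$. Then $I$ is definable over $L_r$ without parameters, and it contains $\Z$. For $w=z$ and $f=\sin\pi z$ we have $Z_{w,f}=\Z$. Hence $I=\Z$.
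\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Items 2 and 3, and the last assertion of item 1, follow at once from Theorems \ref{several}, \ref{disc} and \ref{plane}. It remains to treat a domain $U$ that need not contain the origin. Let $R$ be $\H(U)$ or $\M(U)$, and choose a point of $U$ whose first two coordinates lie in $\Q(i)$. By Theorem \ref{several}, applied in coordinates centred at that point, no algorithm decides whether $R$ satisfies $\theta(i)$, given a positive-existential $L_{z_1,z_2}$-formula $\theta(x)$.

If some positive-existential formula $\chi(x)$ is true of $i$ and false of $-i$ in $R$, fix one. Otherwise let $\chi(x)$ be $x=x$. In the latter case $\theta(-i)$ implies $\theta(i)$ for every $\theta$, since otherwise $\theta(-x)$ would be such a formula. In both cases, $\theta(i)$ is equivalent to the positive-existential $L_{z_1,z_2}$-sentence
$$
\exists x\quad x^2+1=0\ \wedge\ \chi(x)\ \wedge\ \theta(x).
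$$
Hence the positive-existential $L_{z_1,z_2}$-theory of $R$ is undecidable.
\end{proof}

\end{document}
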